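\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Kb}{\mathrm{Kb}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Concordance and equivalence of links in $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mapping class group of every closed oriented $3$-manifold acts faithfully on smooth concordance classes of links. More precisely, a diffeomorphism which is not isotopic to the identity changes the smooth concordance class of some link with at most three components. The corresponding statement for topological concordance is false. We thus obtain links which are related by a diffeomorphism of the ambient manifold and are topologically concordant, but are not smoothly concordant. The obstruction is a sign in Seiberg--Witten theory, which prevents a self-concordance of the core of a prism manifold from rotating.
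\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed, oriented $3$-manifold. Two ordered, oriented links in $M$ are \emph{equivalent} if an orientation-preserving diffeomorphism of $M$ carries one to the other. They are \emph{smoothly concordant} if their corresponding components cobound disjoint smooth annuli in $M\times[0,1]$, and \emph{topologically concordant} if they cobound locally flat ones. Isotopy implies both equivalence and concordance. We ask when equivalence implies concordance.

Write $\Mod^+(M)$ for the group of orientation-preserving diffeomorphisms of $M$ up to isotopy. Aceto, Bregman, Davis, Park and Ray \cite{ABDPR} proved that $\Mod^+(M)$ acts faithfully on isotopy classes of knots when $M$ is prime or a connected sum of copies of $S^1\times S^2$. They identify twists along separating spheres as the main difficulty in general, and report that Etnyre and Margalit have announced a proof for non-prime $M$. Our main result is that, for every $M$, each non-trivial mapping class is already visible up to concordance.

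\begin{theorem}\label{thm:main}
Let $M$ be a closed, oriented $3$-manifold, and let $f\colon M\to M$ be an orientation-preserving diffeomorphism which is not isotopic to the identity. Then there is a link $L\subseteq M$ with at most three components such that $L$ and $f(L)$ are not smoothly concordant.

In particular, equivalent links in $M$ are always smoothly concordant if and only if $\Mod^+(M)$ is trivial.
\end{theorem}

For irreducible $M$ this follows from \cite[Theorem 1.2]{ABDPR}, since concordant knots are homotopic. For sphere twists, concordance is much harder to obstruct than isotopy. For instance, the Gluck twist of $S^1\times S^2$ changes the isotopy class of every winding number one knot other than $S^1\times\{pt\}$ \cite[Theorem 1.5]{ABDPR}, yet all these knots are concordant \cite{DNPR}.

In fact no topological argument can prove Theorem \ref{thm:main}. Let $M$ be a connected sum of two metacyclic prism manifolds (defined in Section \ref{sec:tori}), for example two copies of the quotient of $S^3$ by the binary dihedral group of order $12$. Let $\tau$ be the twist along the connected sum sphere. Then $\tau$ is homotopic to the identity \cite{He} but not isotopic to it \cite{FW}. Kwasik and Schultz \cite{KS} proved that there is a homeomorphism of $M\times[0,1]$ restricting to the identity at one end and to $\tau$ at the other. The image of $L\times[0,1]$ is a topological concordance from $L$ to $\tau(L)$. This gives the following.

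\begin{corollary}\label{cor:exotic}
For these $M$ and $\tau$, every link $L\subseteq M$ is topologically concordant to $\tau(L)$, but there is a three-component link $L$ which is not smoothly concordant to $\tau(L)$.
\end{corollary}

The pairs $(M,L)$ and $(M,\tau(L))$ are diffeomorphic, so no invariant of the pair can tell them apart. Moreover a concordance, unlike a pseudo-isotopy, provides no diffeomorphism of $M\times[0,1]$ to work with.

We now outline the proof. By Property A for $3$-manifold groups \cite[Theorem 1.4]{ABDPR}, it is enough to treat sphere twists. A concordance from a knot $J$ to $f(J)$ closes up to a torus in the mapping torus of $f$. Each summand of $M$ singles out, by a twisted linking number, a framed curve on this torus running once around the mapping torus. For suitable $J$ a cup product identity shows that two summands single out the same curve. We then prove that the spin structure on this curve is dictated by the summand, unless the summand is a lens space or $S^1\times S^2$. A twist between the two summands makes their answers disagree.

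For most summands the spin structure is determined by a bordism argument. For metacyclic prism manifolds the statement is a smooth rigidity theorem for self-concordances of one particular knot, Theorem \ref{thm:rigid}. Its proof uses Nakamura's $\Pin^-(2)$-monopole equations \cite{Na}. We count solutions modulo $4$, which amounts to retaining the sign of a degree like the one Miyazawa studies up to sign in \cite{Mi}. We correct the count by a mod $2$ index, in the spirit of \cite{MRS}; this index is the one behind Witten's $SU(2)$ anomaly \cite{Wi}. A definite cobordism, of the kind used by Ozsv\'ath and Szab\'o for lens spaces \cite{OS}, then forces the counts for two different flat connections to agree. The cup product identity is a twisted form of the relation among triple linking numbers of surfaces \cite{CKSS}.

\begin{remark}
The link in Corollary \ref{cor:exotic} consists of a core circle in each summand and a third knot linking both. We do not know whether a single component always suffices in Theorem \ref{thm:main}.
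\end{remark}

\subsection*{Outline}
Section \ref{sec:tori} defines the framed curves and gives the bordism argument. Section \ref{sec:prism} proves the rigidity theorem for prism manifolds. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\subsection*{Notation and conventions}
Manifolds and concordances are smooth from now on, and $I=[0,1]$. For a character $\lambda$ with values in $\{\pm1\}$, we write $\Z_\lambda$, $\Q_\lambda$ and $\R_\lambda$ for the associated local systems. A manifold \emph{over} a space comes with a map to that space. We abbreviate positive scalar curvature to \emph{psc}. Our references for $3$-manifolds and their mapping class groups are \cite{AFW} and \cite{Survey}.

\section{Concordances and tori in mapping tori}\label{sec:tori}

A \emph{sphere twist} is supported in a collar $S^2\times I$, where it rotates $S^2\times\{u\}$ through the angle $2\pi u$ about a fixed axis. By a \emph{twist} we mean a product $f$ of sphere twists with disjoint collars. The components of the complement of the collars are the \emph{regions}. Put $\pi=\pi_1(M)$ and
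\[
X_f=M\times I\,/\,(f(x),1)\sim(x,0).
\]
Then $\pi_1(X_f)=\pi\times\Z$, where $\Z$ is generated by a circle $\{x\}\times S^1$ with $x$ in a region.

Suppose that $X_f$ is spin, as it is when all the spheres separate. For a region $U$, set $\eps(U)=1$ if the circles $\{x\}\times S^1$, $x\in U$, with their product framing, vanish in $\Omega_1^{\Spin}=\Z/2$. Set $\eps(U)=0$ otherwise. Since a full rotation generates $\pi_1(SO(3))$, the value of $\eps$ changes across each collar. Similarly, a spin structure on a torus $T^k$ determines a homomorphism $\eps\colon H_1(T^k)\to\Z/2$. It equals $1$ on a primitive class exactly when the corresponding circle, with its translation-invariant framing, bounds.

A concordance from a knot $J$ to $f(J)$ closes up to a torus $T\subseteq X_f$. We call $T$ \emph{based} if it contains a loop which has degree one over $S^1$ and is trivial in $\pi$. This is automatic if the class of $J$ generates its own centralizer in $\pi$.

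If $T$ has trivial normal bundle, let $\partial_T\cong T^3$ be the boundary of a tubular neighbourhood, with meridian $\mu$. Note that $\eps(\mu)=1$. A class $t\in H_1(\partial_T)$ is \emph{vertical} if it has degree one over $S^1$ and is trivial in $\pi$. We say that $t$ \emph{has the type of} $U$ if $\eps(t)=\eps(U)$. Since $t$ is trivial in $\pi$, this does not depend on the spin structure.

\subsection{Models}
Let $E$ be the orientable twisted $I$-bundle over the Klein bottle $\Kb$, with
\[
\Pi=\pi_1(E)=\langle x,y\mid xyx^{-1}=y^{-1}\rangle,\qquad \Lambda=\pi_1(\partial E)=\langle z,y\rangle,\qquad z=x^2.
\]
For coprime $n,m\ge1$, the \emph{prism manifold} $P(n,m)$ is the filling of $E$ along the slope $z^ny^m$. It is spherical, and its group has order $4mn$. Its \emph{core} $K$ is the core of the filling solid torus. Let $\lambda(x)=-1$ and $\lambda(y)=1$. Then $H_1(P(n,m);\Z_\lambda)=\Z/m$ is generated by $K$.

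We call $P(n,m)$ \emph{metacyclic} if $m\ge3$ is odd. Its group is then $\Z/m\rtimes\langle x\rangle$, where $x$ has order $4n$. The class of $K$ generates the image of $\Lambda$, which is its own centralizer.

A \emph{model} is a connected sum $M=M_1\#M'$, where $M'$ is a spherical space form, possibly $S^3$, and $M_1$ is one of the following:
\begin{itemize}
\item a metacyclic prism manifold, with $\lambda$ as above;
\item $S^3/Q_8=P(1,2)$, with $\lambda$ as above;
\item $T^3$, with $\lambda(e_1)=-1$ and $\lambda(e_2)=\lambda(e_3)=1$.
\end{itemize}
We extend $\lambda$ trivially over $M'$. Then $H_*(M;\Q_\lambda)=0$ and
\[
H_1(M;\Z_\lambda)=H_1(M_1;\Z_\lambda)\oplus H_1(M';\Z).
\]
For any twist of a model, one region contains a punctured copy of $M_1$. The \emph{type of $M_1$} is the type of that region.

\begin{lemma}\label{lem:linking}
Let $f$ be a twist of a model. Let $T\subseteq X_f$ be the based torus of a concordance from $J$ to $f(J)$, where $\lambda$ is trivial on $J$. Let $r$ be the order of $[J]\in H_1(M;\Z_\lambda)$.
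\begin{enumerate}
\item We have $H_2(X_f;\Z_\lambda)=H_2(\pi\times\Z;\Z_\lambda)$, and $[T]=[J]\times[S^1]$.
\item There is a class $\zeta_T\in H^1(X_f\smallsetminus T;\Z_\lambda)$ with $\zeta_T(\mu)=r$, unique up to torsion. In particular $T$ has trivial normal bundle.
\item The reduction of $\zeta_T$ modulo $r$ is pulled back from a class $u\in H^1(\pi;(\Z/r)_\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $\pi_2(X_f)$ is generated by the connected sum sphere. This sphere bounds the punctured $M'$, on which $\lambda$ is trivial. Hopf's exact sequence gives (1), since $T$ is based. As $H_*(X_f;\Q_\lambda)=0$, the exact sequence of the pair $(X_f,X_f\smallsetminus T)$ gives (2).

The reduction of $\zeta_T$ extends to a class $u\in H^1(\pi\times\Z;(\Z/r)_\lambda)$, whose Bockstein is dual to $\pm[T]$. Represent $[J]$ by curves in the two summands which miss the collars. Since the summands are irreducible, this shows that the Bockstein of $u$ is pulled back from $\pi$. The component of $u$ along the $\Z$ factor lies in $H^0(\pi;(\Z/r)_\lambda)$. The Bockstein is injective on this group, because $H^0(\pi;\Z_\lambda)=0$. So that component vanishes.
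\end{proof}

We call a vertical class $t$ \emph{normalized} if $\zeta_T(t)=0$. By (3), every vertical class becomes normalized after adding a multiple of $\mu$.

\subsection{The summands $S^3/Q_8$ and $T^3$}

\begin{proposition}\label{prop:bordism}
In the setting of Lemma \ref{lem:linking}, suppose that $M_1$ is $S^3/Q_8$ or $T^3$, and that $c(J)=1$ for some $c\in H^1(\pi_1(M_1);\Z/2)$. Then every normalized class $t$ has the type of $M_1$.
\end{proposition}

\begin{proof}
The class $u$ defines a flat plane bundle $\mathcal L$ over $B\pi$ with $w_1(\mathcal L)=\lambda$. The class $\zeta_T/r$ gives a section of $\mathcal L$ over $X_f$ which vanishes transversely, exactly along $T$, and has winding number zero along $t$. The flat line bundle $\ell_c$ defined by $c$ has a section whose zero set meets $T$ in one circle parallel to $t$. Together these give a section of $\mathcal V=\mathcal L\oplus\ell_c$ with a single circle of zeros. The flat trivialization of $\mathcal V$ frames this circle as $t$.

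Attach a copy of $D^3\times S^1\times I$ to $X_f\times I$ along the mapping torus of each twisting sphere and of the connected sum sphere. The result is a spin bordism $Z$ over $B\pi$ from $X_f$ to a disjoint union of $M_1\times S^1$, $M'\times S^1$ and copies of $S^3\times S^1$. On these products use sections pulled back from the first factor, with the section of $\ell_c$ nowhere zero except on $M_1$. Since $c(J)=1$, the section of $\mathcal V$ has an odd number of zeros on $M_1$.

Extend the sections generically over $Z$. Let $\Theta$ be the $3$-manifold of zeros of the section of $\mathcal L$, and let $\Sigma\subseteq\Theta$ be the surface of zeros of the section of $\mathcal V$. The boundary of $\Sigma$ consists of $t$ and an odd number of product circles in $M_1\times S^1$.

All vertical circles are null-homotopic in $B\pi$. We may therefore cap off $\Theta$ with solid tori, and $\Sigma$ with their meridian discs, obtaining closed manifolds $\bar\Sigma\subseteq\bar\Theta$ over $B\pi$. The group $H_3(\pi_1(M_1);\Z_\lambda)$ is a quotient of $H_3(M_1;\Z_\lambda)=0$. Hence $[\bar\Theta]\in H_3(\pi;\Z_\lambda)$ comes from $\pi_1(M')$, and $[\bar\Sigma]=c\cap[\bar\Theta]=0$ in $H_2(\pi;\Z/2)$.

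Since $w_1(\bar\Sigma)=w_1(\mathcal V)$ and $w_2(\bar\Sigma)=w_1(\bar\Sigma)^2$, we obtain
\[
w_2(T\bar\Sigma\oplus\mathcal V)[\bar\Sigma]=w_2(\mathcal V)[\bar\Sigma]=0.
\]
Over $\Sigma$ this bundle is $TZ$, which is spin. The obstruction to extending its spin structure over a capping disc is the class of the framed boundary circle in $\Omega_1^{\Spin}$. These classes therefore sum to zero, as required.
\end{proof}

\section{Self-concordances in metacyclic prism manifolds}\label{sec:prism}

This section is devoted to the following result, the only step which needs gauge theory.

\begin{theorem}\label{thm:rigid}
Let $M=P\#M'$ be a model in which $P=P(n,m)$ is metacyclic, with core $K$. Let $f$ be a twist whose collars miss $K$, and let $T\subseteq X_f$ be the torus of a smooth concordance from $K$ to itself. Then every normalized class $t$ has the type of $P$.
\end{theorem}

The twist $f$ is the identity near $K$ and acts trivially on the fundamental group of its complement. So regluing $M\times I$ by the identity instead of $f$ does not affect the statement, and we assume that $f$ is the identity. The statement is also independent of the orientation of $M$.

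Write $G=\pi_1(P)$, $s=z^ny^m$ and $E^+=E\#M'$. Fix a spin structure on $M$. On $\partial E$ we have $\eps(s)=1$, and $\eps(z)=1$ because $z$ bounds a M\"obius band in $E$.

\subsection{The mod $2$ index}
Let $\Pin(2)=S^1\cup jS^1\subseteq Sp(1)$. On a spin $4$-manifold the spinor bundles are quaternionic. Twisting them by a $\Pin(2)$-bundle with connection $B$ gives real bundles of rank four and a real Dirac operator $D_B$. Its index equals the complex index of the Dirac operator twisted by the associated $\mathbb C^2$-bundle.

On a spin $5$-manifold the same construction gives a real skew-adjoint operator. We write $\ind_2$ for the dimension of its kernel modulo $2$. Boundary faces are always extended to cylindrical ends, on which the operator is required to be invertible. We use the following standard facts; see \cite{AS,BCLR,Do}.

\begin{itemize}
\item[(I1)] The index $\ind_2$ is invariant under deformation and additive under gluing along faces. It is a bordism invariant of closed $5$-manifolds.
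\item[(I2)] It vanishes if the metric is psc and the connection is flat. It also vanishes if the holonomy lies in $\langle j\rangle$, since the operator is then complex linear.
\item[(I3)] Consider a path of metrics and connections on a $4$-manifold $W$, with $D_B$ invertible at both ends. Then $\ind_2(W\times I)=0$ if and only if the path matches the canonical orientations of the determinant line of $D_B$ at its two ends.
\item[(I4)] If $S^1$ has the non-bounding spin structure, then $\ind_2(W\times S^1)$ is the index of $D_B$ on $W$ modulo $2$.
\end{itemize}

For $\theta\in\R$ define $\rho(\theta)\colon\Pi\to\Pin(2)$ by
\[
x\mapsto j,\qquad y\mapsto(-1)^{\eps(y)}e^{2\pi i\theta}.
\]
These are the holonomies of a path of flat connections on one bundle over $\Kb$. Spinors twisted by $\rho(\theta)$ have holonomy $1$ along $z$ and $e^{2\pi i\theta}$ along $y$. The representation $\rho(\theta)$ extends over the filling along a slope $z^{n'}y^{m'}$ with $\eps=1$ exactly when $m'\theta\in\frac12+\Z$. Put
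\[
\theta_0=\tfrac12,\qquad \theta_1=\tfrac12+\tfrac1m,\qquad \rho_i=\rho(\theta_i)\colon G\to\Pin(2).
\]
The image of $\rho_0$ is $\langle j\rangle$.

Let $Y$ be a closed Riemannian spin $3$-manifold over $BG$, whose Dirac operators twisted by $\rho_0$ and $\rho_1$ are invertible. Define
\[
\delta(Y)=\tfrac12\big(\eta(Y,\rho_1)-\eta(Y,\rho_0)\big),
\]
using the $\eta$-invariants for the associated $\mathbb C^2$-bundles.

\begin{lemma}\label{lem:eta}
The number $\delta(Y)$ lies in the localization $\Z_{(2)}$. If $Z$ is a compact spin $5$-manifold over $BG$ with boundary $Y\times S^1$, where $S^1$ is non-bounding and the map to $BG$ factors through $Y$, then $\ind_2(Z,\rho_1)\equiv\delta(Y)\pmod 2$.
\end{lemma}

\begin{proof}
Let $p\colon G\to\langle x\rangle\subseteq G$ be the retraction with kernel $\Z/m$, so that $\rho_1p=\rho_0p=\rho_0$. For a manifold $N$ over $BG$, write $N^p$ for $N$ with its map composed with $p$. Since $m$ is odd, $p$ induces the identity on $\Omega_*^{\Spin}(BG)\otimes\Z_{(2)}$. By (I1) and (I2), it follows that $\ind_2(\,\cdot\,,\rho_1)$ vanishes on closed $5$-manifolds over $BG$.

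It also follows that, for some odd $a$, there is a spin bordism $U$ over $BG$ from $a$ copies of $Y$ to $a$ copies of $Y^p$. The index theorem \cite{APS} gives
\[
\ind(U,\rho_1)-\ind(U,\rho_0)=\pm a\,\delta(Y),
\]
and $\ind(U,\rho_0)$ is even by complex linearity. Now close up $U\times S^1$ using $a$ copies of $Z$ and $a$ copies of $Z^p$. By (I1), (I2) and (I4), the number $a\ind_2(Z,\rho_1)+\ind(U,\rho_1)$ is even.
\end{proof}

\subsection{A cobordism carrying two connections of index zero}
Choose a slope $s'=z^{n'}y^{m'}$ with $n',m'\ge1$, $nm'-mn'=\pm1$ and $\eps(s')=1$. This is possible because we may add multiples of $s$. Let $V$ be the trace of surgery on $K$ along $s'$. It is a spin cobordism from $M$ to $P(n',m')\#M'$. Give its ends the psc metrics obtained from round metrics by connected sum \cite{GL}.

The intersection form on $H^2(V;\R_\lambda)$ is non-degenerate of rank one. After reversing the orientation of $M$ if necessary, it is negative definite.

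We have $V=(E^+\times I)\cup R$, where $R$ is a $4$-ball. Its boundary consists of $\partial E\times I$ and the two filling solid tori. Put $k=(m+1)/2$. Since $m$ and $m'$ are coprime and $0<k<m$, there is an integer $l$ with
\begin{equation}\label{eq:overlap}
\frac{l-1}{m'}<\frac km<\frac l{m'}.
\end{equation}
Let $\theta'=(l-\frac12)/m'$, so that $0<\theta'<1$.

For $i=0,1$ we define a connection $B_i$ on $V$. On $E^+\times I$ it follows the path of flat connections from $\rho(\theta_i)$ to $\rho(\theta')$. It is flat on the two solid tori, and it is extended across $R$. Thus $B_0$ and $B_1$ differ on the incoming end of $V$ and agree on the outgoing end.

\begin{lemma}\label{lem:sharp}
Both $D_{B_0}$ and $D_{B_1}$ have index zero on $V$. Moreover $\delta(M)$ is a unit in $\Z_{(2)}$.
\end{lemma}

\begin{proof}
The trace of a connected sum carries a psc metric \cite{Ga}. By additivity of the index, it is therefore enough to compute the indices when $M'=S^3$.

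The double cover $\widetilde V$ defined by $\lambda$ has an action of the torus $(\Lambda\otimes\R)/\Lambda$. The index of $D_{B_i}$ is the complex index on $\widetilde V$ of the Dirac operator twisted by the resulting line bundle. Coning off the two ends, which are round lens spaces, does not change this index. It produces a closed torus orbifold with four fixed points. The orbit space is a quadrilateral, and the circles collapsing along its sides are $s$, $s'$ and their images under $y\mapsto y^{-1}$.

Choose the connection to be invariant. The holonomy of twisted spinors along the orbits defines a moment map from the orbit space to $\operatorname{Hom}(\Lambda,\R)$. Use coordinates $(u,\theta)$ on this plane, given by the values on $z$ and $y$. Then $\alpha=nu+m\theta$ and $\beta=n'u+m'\theta$ are also integral coordinates.

The sides of the orbit space map to the lines $\alpha=m\theta_i$ and $\beta=m'\theta'$, and to their mirror images in the line $u=0$. These four lines bound the double of a triangle $\Delta$ with one side on $u=0$. In the fixed point formula for the equivariant index, each vertex contributes, with a sign, the characters in one quadrant cut out by its two lines. The total is, up to sign, the sum of the characters inside the doubled triangle; see \cite{KT}, and \cite{HM} for orbifolds. So we must check that $\Delta$ contains no lattice point.

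If $\theta_i\le\theta'$, then
\[
\Delta=\{\alpha\ge m\theta_i,\ \ \beta\le m'\theta',\ \ \alpha/m\le\beta/m'\}.
\]
Both $m\theta_i$ and $m'\theta'$ lie in $\frac12+\Z$. A lattice point in $\Delta$ would therefore give
\[
\frac km\le\theta_i+\frac1{2m}\le\theta'-\frac1{2m'}=\frac{l-1}{m'},
\]
contradicting \eqref{eq:overlap}. If $\theta_i\ge\theta'$, the inequalities defining $\Delta$ are reversed. A lattice point would then give $k/m\ge\theta_i-\frac1{2m}\ge l/m'$, again a contradiction. So both indices vanish.

Now let $M'$ be arbitrary. The integral over $V$ of the second Chern character form of $B_i$ is the area $mm'(\theta'-\theta_i)^2$ of the doubled triangle, up to a sign independent of $i$. Subtracting the index formulas \cite{APS} for $B_0$ and $B_1$ gives
\[
\pm\delta(M)=mm'\big((\theta'-\theta_0)^2-(\theta'-\theta_1)^2\big)=2l-1-\frac{2km'}{m}.
\]
This is a ratio of odd integers.
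\end{proof}

\subsection{Counting monopoles modulo $4$}
Let $W$ be a compact spin $4$-manifold with a $\Pin(2)$-bundle, and let $\lambda$ be the character given by $\Pin(2)\to\pi_0(\Pin(2))$. Suppose that $\partial W$ has a fixed psc metric and a fixed flat connection. We call $W$ \emph{admissible} if
\begin{itemize}
\item the groups $H^*(\partial W;\R_\lambda)$, $H^0(W;\R_\lambda)$ and $H^1(W;\R_\lambda)$ vanish;
\item the intersection form on $H^2(W;\R_\lambda)$ is negative definite; and
\item the Dirac operator has index zero.
\end{itemize}
By \emph{data} on $W$ we mean a metric and a connection $B$ extending those on the boundary.

Attach cylindrical ends, and consider the equations
\begin{equation}\label{eq:SW}
D_{B+a}\psi=0,\qquad d^+a=q(\psi),\qquad d^*a=0.
\end{equation}
Here $a$ is a $1$-form with values in $i\R_\lambda$ and $\psi$ is a twisted positive spinor, both of class $L^2_3$. The map $q$ is the usual quadratic map. It is defined on twisted spinors because $q(\psi j)=-q(\psi)$. These are the equations of \cite{Na} in Coulomb gauge, and we do not divide by any gauge group.

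\begin{lemma}\label{lem:count}
For generic data on an admissible $W$, the solutions of \eqref{eq:SW} are non-degenerate, and their number is an odd integer $2\kappa(W)+1$. Modulo $2$, the number $\kappa(W)$ has the following properties.
\begin{enumerate}
\item Its values for two choices of data differ by $\ind_2(W\times I)$.
\item If admissible $W$ and $W'$ are joined along a boundary component by a sufficiently long neck, then $\kappa(W\cup W')=\kappa(W)+\kappa(W')$.
\item It vanishes for a product cobordism with product data.
\end{enumerate}
\end{lemma}

\begin{proof}
Admissibility makes $d^*\oplus d^+$ invertible, so \eqref{eq:SW} is a Fredholm problem of index zero. Locally these are the Seiberg--Witten equations. The Weitzenb\"ock formula therefore gives
\[
\Delta|\psi|^2+\tfrac12\operatorname{scal}\,|\psi|^2+C_1|\psi|^4\le C_2|F_B^+|\,|\psi|^2
\]
with $C_1>0$. The maximum principle proves (3). In general it bounds $|\psi|$, and shows that $\psi$ decays exponentially along the ends at a uniform rate. Since $a$ is determined by $q(\psi)$, elliptic regularity shows that the solution set is compact. The same holds over any compact family of data.

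The usual Sard--Smale argument, using compactly supported changes of $B$ and unique continuation, makes every solution non-degenerate. This includes the solution $(0,0)$, so $D_B$ is invertible. The other solutions come in pairs $(a,\pm\psi)$, and $\kappa(W)$ is the number of pairs.

Orient the determinant line so that $(0,0)$ counts with sign $+1$. The linearizations along the rays from $(0,0)$ to $(a,\psi)$ and to $(a,-\psi)$ are conjugate, so the two members of a pair have the same sign. The signed count of solutions is thus congruent to $2\kappa(W)+1$ modulo $4$. It is constant along a path of data, provided that the orientation is carried along the path. By (I3), this changes our normalization by the sign $(-1)^{\ind_2(W\times I)}$. This proves (1).

For (2), the same differential inequality shows that $\psi$ decays exponentially from both sides towards the middle of the neck, uniformly in its length. The inverse of $d^*\oplus d^+$ is also uniformly bounded. So, as the neck grows, every sequence of solutions has a subsequence converging to a pair of solutions on $W$ and $W'$. The translation-invariant linear operator on the neck is invertible. Hence the implicit function theorem gives exactly one solution near each such pair, and it is non-degenerate, as in \cite[Chapter 4]{Do}. The numbers of solutions therefore multiply, which proves (2).
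\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
Let $E_C\subseteq M\times I$ be the exterior of the concordance. The class $t$ identifies $\partial E_C$ with $\partial(E^+\times I)$. By the Mayer--Vietoris sequence, the inclusion of either end $E^+\hookrightarrow E_C$ induces an isomorphism on homology with $\Z[\pi]$ coefficients.

\smallskip
\emph{Step 1. The standard map $\partial E_C\to\Kb$ extends over $E_C$.}

Let $\Gamma$ be the kernel of $\pi_1(E_C)\to G$. The homology of the $G$-cover of $E_C$ is that of the $G$-cover of $E^+$. So $H_1(\Gamma)/\text{torsion}$ is the kernel of $\Pi\to G$, which is a lattice in $\Lambda$. Dividing $\pi_1(E_C)$ by the kernel of $\Gamma\to H_1(\Gamma)/\text{torsion}$ therefore gives a homomorphism $\pi_1(E_C)\to\Pi$ which is the standard one on the bottom end.

On the top end, based using $t$, this homomorphism kills the finite group $\pi_1(M')$ and induces an automorphism $\phi$ of $\Pi$. The automorphism $\phi$ fixes $\Lambda$, so $\phi(x)=xy^b$ for some $b$. Evaluate the crossed homomorphism $\zeta_T$ on $txt^{-1}$. This gives $b\,\zeta_T(y)=\pm2\zeta_T(t)=0$, so $\phi$ is the identity. The extension exists because $\Kb$ is aspherical.

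\smallskip
\emph{Step 2. A bordism from $E_C$ to the product.}

The spin structures on $\partial E_C$ and $\partial(E^+\times I)$ agree, since they agree on the two ends and $\partial E$ is connected. So $E_C\cup-(E^+\times I)$ defines a class in $\Omega_4^{\Spin}(\Kb)$. It has signature zero. The Atiyah--Hirzebruch spectral sequence shows that such a class is determined by the Arf invariant of the preimage of a point.

The non-trivial class is represented by $Y_0\times S^1$, where $Y_0$ is the double of $E$. Here $Y_0$ is a flat circle bundle over $\Kb$. We give it a spin structure extending that of $E$, and make both its fibre and the factor $S^1$ non-bounding. A harmonic spinor on a closed flat manifold is parallel. So the Dirac operators on $Y_0$ and $Y_0\times S^1$ twisted by $\rho(\theta)$ are invertible for $0<\theta<1$. The $\eta$-invariant is constant along such a path of flat connections, and hence $\delta(Y_0)=0$.

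We obtain a spin bordism $Z_0$ over $\Kb$, relative to the boundary, from $E_C\sqcup Q$ to $E^+\times I$. Here $Q$ is either empty or $Y_0\times S^1$.

\smallskip
\emph{Step 3. Comparing the two flat connections.}

Fill $E_C$ along $s$ or $s'$ to obtain cobordisms $W_s$ and $W_{s'}$, and put $V_C=E_C\cup R$. Filling $Z_0$ in the same three ways gives bordisms
\[
Z_s\colon W_s\sqcup Q\to M\times I,\qquad Z_{s'}\colon W_{s'}\sqcup Q\to(P(n',m')\#M')\times I,\qquad Z_V\colon V_C\sqcup Q\to V.
\]
The bordism $Z_s$ carries the flat connections $\rho_0$ and $\rho_1$, and $Z_{s'}$ carries $\rho(\theta')$. For $i=0,1$, the bundle of $B_i$ extends over $Z_V$ by pulling back from $\Kb$ on $Z_0$. Absorbing collars gives diffeomorphisms, compatible with these bundles,
\begin{equation}\label{eq:commute}
W_s\cup V\cong V_C\cong V\cup W_{s'},\qquad Z_s\cup(V\times I)\cong Z_V\cong(V\times I)\cup Z_{s'}.
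\end{equation}

All the cobordisms here are admissible. Indeed, $W_s$ and $W_{s'}$ are $\R_\lambda$-acyclic. Their Dirac index is zero because they have signature zero and equal data at their two ends. For $V$ and $V_C$ we use Lemma \ref{lem:sharp} and additivity.

For each of the three bordisms $Z$, from $W\sqcup Q$ to $W'$ say, define
\[
\omega(Z)=\ind_2(Z)+\kappa(W)+\kappa(W')\in\Z/2.
\]
By Lemma \ref{lem:count}(1) and (I1), this is independent of the data on $W$ and $W'$. By Step 2, it is also independent of which connection $\rho(\theta)$, $0<\theta<1$, is used on $Q$.

Compute $\omega(Z_V)$ using a long neck in each of the two decompositions \eqref{eq:commute}, and apply Lemma \ref{lem:count}(2) and (I1). The term $\kappa(V)$ occurs twice and cancels, leaving
\[
\omega(Z_s,\rho_i)=\omega(Z_V,B_i)=\omega(Z_{s'},\rho(\theta'))\qquad(i=0,1).
\]
The right-hand side does not depend on $i$. Now $W_s$ is $M\times I$ itself. So we may use product data on both sides of $Z_s$, and then both $\kappa$ terms vanish. Therefore
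\begin{equation}\label{eq:vanish}
\ind_2(Z_s,\rho_1)=\ind_2(Z_s,\rho_0)=0,
\end{equation}
where the second equality is (I2).

\smallskip
\emph{Step 4. Conclusion.}

Glue together the two lateral faces $M\times I$ of $Z_s$. This gives a spin bordism over $BG$ from $(M\times S^1)\sqcup Q$ to $M\times S^1$, with the same mod $2$ index. The first copy of $M\times S^1$ is the one containing $T$. Choose the gluing so that its circle factor bounds, and cap it off with $M\times D^2$, which is psc. The maps to $BG$ agree here because $t$ is trivial in $\pi$.

In the second copy of $M\times S^1$, the class $t$ is a product circle. Suppose that $t$ does not have the type of $P$. Then the circle factor of the second copy is non-bounding. Since $\delta(Y_0)=0$, Lemmas \ref{lem:eta} and \ref{lem:sharp} give
\[
\ind_2(Z_s,\rho_1)\equiv\delta(M)\equiv1\pmod2.
\]
This contradicts \eqref{eq:vanish}. \qed

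\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Suppose that $f$ preserves the smooth concordance class of every link with at most three components. We show that $f$ is isotopic to the identity.

Concordant knots are homotopic, so $f$ preserves every conjugacy class of $\pi$. By \cite[Theorem 1.4]{ABDPR}, such an automorphism of $\pi$ is inner. The kernel of $\Mod^+(M)\to\operatorname{Out}(\pi)$ is generated by sphere twists \cite{Mc}, \cite[Proposition 2.1]{HW}. More precisely, build $M$ from a punctured $S^3$ by attaching punctured irreducible summands and copies of $S^2\times I$. Then the kernel is generated by the twists along the boundary spheres of these summands and along the middle spheres of the copies of $S^2\times I$; compare \cite[Remark 1.6]{ABDPR}. These twists commute and have order at most two. So we may assume that $f$ is the product of some subset of them.

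\subsection{Non-separating spheres}
Suppose that $f$ includes the twist along one of the non-separating spheres. Let $J$ be a knot in the class $w$ of the corresponding free generator of $\pi$. Choose it to cross that collar once, along the axis of rotation, and to miss the other collars. Then $f(J)=J$, and the torus $J\times S^1\subseteq X_f$ has self-intersection $\pm1$.

Let $L$ consist of three parallel copies of $J$. A concordance from $L$ to $f(L)$ gives disjoint based tori $T_1,T_2,T_3$. They lift to the cover of $X_f$ with group $\langle w\rangle\times\Z$, where they differ from each other and from $J\times S^1$ by spherical homology classes. Spherical classes are represented in any fibre, so they have zero intersection with each other and $w_2$ vanishes on them. Hence $T_1\cdot T_1$ is odd, while
\[
T_1\cdot T_1=(T_1-T_2)\cdot(T_1-T_3)=0.
\]
This contradiction shows that $f$ involves only separating spheres.

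\subsection{Separating spheres}
The twist around a lens space summand is trivial, because a punctured lens space has a circle action rotating its boundary. The product of the twists around all the irreducible summands is trivial as well, by rotating the punctured $S^3$. So, if $f$ is not isotopic to the identity, there are irreducible summands $N_1$ and $N_2$, neither a lens space, such that $f$ twists around $N_1$ but not around $N_2$. In $X_f$ we then have
\begin{equation}\label{eq:types}
\eps(N_1)\ne\eps(N_2).
\end{equation}
We derive a contradiction.

\subsubsection*{Passing to models}
For $i=1,2$ we choose a subgroup $H_i\le\pi_1(N_i)$, with corresponding cover $\widehat N_i$, and two closed manifolds $M_i$ and $M_i'$ in which $\widehat N_i$ embeds. By geometrization and the classification of spherical space forms \cite{AFW}, there are three cases.
\begin{itemize}
\item $N_i$ is a metacyclic prism manifold. Take $\widehat N_i=M_i=M_i'=N_i$.
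\item $\pi_1(N_i)$ is finite and contains $Q_8$. Take $H_i=Q_8$ and $\widehat N_i=M_i=M_i'=S^3/Q_8$. We call this case \emph{quaternionic}.
\item $N_i$ is aspherical. If it is hyperbolic, take a Schottky subgroup of rank two, so that $\widehat N_i$ is an open handlebody. Otherwise take $H_i\cong\Z^2$, so that $\widehat N_i\cong T^2\times\R$ \cite{Si}. Take $M_i=T^3$, with the generators of $H_i$ mapping to $e_1$ and $e_2$, and take $M_i'=S^3$.
\end{itemize}

Let $\widehat M$ be the cover of $M$ with group $H=H_1*H_2$. It is a connected sum, along a tree, of $\widehat N_1$, $\widehat N_2$ and copies of $S^3$ and $\R^3$. Each compact subset of $\widehat M$ therefore embeds in both of the models
\[
M^{(1)}=M_1\#M_2',\qquad M^{(2)}=M_2\#M_1'.
\]
Let $\lambda_i$ be the character of $M^{(i)}$, and also its pullback to $H$.

Let $S\subseteq\widehat M$ be a sphere outside the lifted collars which separates $\widehat N_1$ from $\widehat N_2$. Let $\sigma\in H^1(H;\Q_{\lambda_1\lambda_2})$ be dual to $S$. If $x_i\in H_i$ satisfy $\lambda_i(x_i)=-1$, then $\sigma([x_1,x_2])\ne0$. On the other hand, $\sigma$ vanishes on $H_i\cap\ker\lambda_i$.

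\subsubsection*{The link}
Put $y_i=1$ if $N_i$ is metacyclic. Otherwise let $y_i\in H_i$ be the generator mapping to $y$ or $e_2$, and choose $c_i\in H^1(\pi_1(M_i);\Z/2)$ with $c_i(y_i)=1$.

Let $H^0\le H$ consist of the elements on which $\lambda_1$ and $\lambda_2$ are trivial and whose classes in both finite groups $H_1(M^{(i)};\Z_{\lambda_i})$ vanish. This subgroup has finite index. So the coset $H^0y_1y_2$ contains elements $w$ and $w'$ with $\sigma(w)\ne0$ and $\sigma(w')=0$.

The group $H^0\cap\ker\sigma$ contains a non-abelian free group. Multiplying by long elements of it, we may assume that the cyclically reduced words of $w$ and $w'$ have length at least two and are not periodic. Each of $w$ and $w'$ then generates its own centralizer in the free product $\pi$.

Let $\widehat L\subseteq\widehat M$ consist of
\begin{itemize}
\item a knot $J$ in the class $w$;
\item the core $K_i$ of $N_i$, for each $i$ such that $N_i$ is metacyclic; and
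\item a knot $J'$ in the class $w'$, if one summand is metacyclic and the other is quaternionic.
\end{itemize}
There are at most three components.

Suppose that $N_i=P(n,m)$ is metacyclic. The twisted linking class $\xi_i$ of $K_i$ in $M^{(i)}$ takes the odd value $m$ on the meridian of $K_i$. Its values on $J$ and $J'$ are multiples of $m$, and a crossing change with $K_i$ alters them by $\pm m$. So we may arrange that
\[
\xi_i(J)\text{ is odd},\qquad \xi_i(J')=0.
\]
By general position, $\widehat L$ projects to an embedded link $L\subseteq M$.

By assumption there is a concordance from $L$ to $f(L)$. Its tori are based, so they lift to the mapping torus of the lifted twist on $\widehat M$. Choose a compact connected submanifold $\Omega\subseteq\widehat M$ which contains $S$ and every collar that it meets. Take it so large that its mapping torus $X_\Omega$ contains the lifted tori, and that chosen vertical loops on them are trivial in $\pi_1(\Omega)$.

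Embed $\Omega$ in $M^{(i)}$, and extend the twist by the identity. Then $X_\Omega$ embeds in the mapping torus $X^{(i)}$ of a twist of the model $M^{(i)}$. Whether a vertical class has the type of a region does not depend on the spin structure, so we may test this in $X^{(i)}$.

We define a class $\zeta_i$, with coefficients $\Z_{\lambda_i}$, on the complement of the tori in $X^{(i)}$. If $N_i$ is not metacyclic, let $\zeta_i=\zeta_{T_J}$. If $N_i$ is metacyclic, then $[T_J]$, or $[T_J]-[T_{J'}]$ when $J'$ is present, vanishes in $H_2(X^{(i)};\Z_{\lambda_i})$ by Lemma \ref{lem:linking}(1). In that case let $\zeta_i$ be a linking class of this cycle, with value $1$ on the meridian $\mu$ of $T_J$.

\begin{lemma}\label{lem:triple}
For $i=1,2$, let $\alpha_i$ be a degree one class with coefficients $\Q_{\lambda_i}$ on the complement of the tori in $X_\Omega$. Then every vertical class $t$ of $T_J$ satisfies
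\[
\alpha_1(\mu)\,\alpha_2(t)=\alpha_2(\mu)\,\alpha_1(t).
\]
\end{lemma}

\begin{proof}
Represent $\sigma$ by a closed form supported near $S\times S^1$. Then $\alpha_1\cup\alpha_2\cup\sigma$ is an untwisted class whose support misses $\partial X_\Omega$. By Stokes' theorem, its integrals over the $3$-tori $\partial_T$ sum to zero.

The class $\sigma$ is pulled back from $H$, so it vanishes on meridians and on vertical classes. It also vanishes on $K_1$, $K_2$ and $J'$. Thus only $\partial_{T_J}$ contributes, and its contribution is
\[
\pm\sigma(w)\big(\alpha_1(\mu)\alpha_2(t)-\alpha_2(\mu)\alpha_1(t)\big).\qedhere
\]
\end{proof}

Choose a vertical class $t$ of $T_J$ with $\zeta_1(t)=0$. Lemma \ref{lem:triple} gives $\zeta_2(t)=0$ as well. The next lemma therefore contradicts \eqref{eq:types}, and completes the proof of Theorem \ref{thm:main}.

\begin{lemma}
The class $t$ has the type of $N_i$ for both $i=1$ and $i=2$.
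\end{lemma}

\begin{proof}
If $N_i$ is not metacyclic, then $c_i(J)=1$ and Proposition \ref{prop:bordism} applies.

Suppose that $N_i$ is metacyclic. The two summands play symmetric roles here, so assume that $i=1$ and work in $X^{(1)}$. Write $K=K_1$, $\lambda=\lambda_1$ and $\xi=\zeta_{T_K}$; this class extends $\xi_1$. Let $t_K$ be a normalized class for $T_K$. By Theorem \ref{thm:rigid}, it has the type of $N_1$. So it is enough to show that $\eps(t)=\eps(t_K)$.

Since $\xi(\mu)=0$ and $\zeta_2(\mu)\neq0$, Lemma \ref{lem:triple} applied to $\xi$ and $\zeta_2$ gives $\xi(t)=0$.

On the exterior of $T_K\cup T_J$, and of $T_{J'}$ if it is present, the pair $(\xi,\zeta_1)$ is represented by a section of the flat $T^2$-bundle with monodromy $\lambda\cdot\mathrm{Id}$. We take this section to be linear on the boundary. The preimage of the zero section is a surface $F$ with normal bundle $\R_\lambda\oplus\R_\lambda$, so $F$ is oriented. This bundle has $w_2=\lambda^2$, which vanishes on every closed oriented surface. Hence the boundary circles of $F$, with their translation-invariant framings, sum to zero in $\Omega_1^{\Spin}$.

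On each boundary $3$-torus, $\partial F$ is dual to $\xi\cup\zeta_1$. Put $d=\xi(J)$, which is odd. For some integers $a$ and $b$, the three parts of $\partial F$ represent
\[
\pm d\,t\ \text{ on }\partial_{T_J},\qquad \mp d\,t_K+a\,z\ \text{ on }\partial_{T_K},\qquad b\,\ell'\ \text{ on }\partial_{T_{J'}},
\]
where $\ell'$ is a longitude of $J'$. For the second part, we have used that $t_K$ and $z$ span the kernel of $\xi$, and that $\partial F$ has degree zero over $S^1$. For the third, we have used that $\xi$ vanishes on both the meridian and the longitude of $J'$.

Every class in $H^1$ of the fundamental group of the model vanishes on $\partial F$. If $J'$ is present, evaluating $c_2$ shows that $b$ is even. Next evaluate the homomorphism $\pi_1(N_1)\to\Z/4$ which sends $x$ to $1$. It is $2$ on $z$ and even on $\ell'$, so $a$ is even too.

Thus $\partial F$ has an even number of parallel circles on $\partial_{T_{J'}}$. On $\partial_{T_J}$ it has an odd number of copies of $t$. On $\partial_{T_K}$ it has an odd number of parallel circles, each congruent to $t_K$ modulo $2$. It follows that $\eps(t)=\eps(t_K)$.
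\end{proof}

\end{document}
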